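# Deterministic Polynomial-Time Approximation of Polytope Volume within a Factor $(\log m)^{o(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume of a polytope given by $m$ inequalities in $\mathbb R^n$ can be approximated in randomized polynomial time. However, already for $m=n^2$, published deterministic polynomial-time algorithms determine its $n$th root only within $O(\sqrt{\log n})$, which is the accuracy of the largest inscribed ellipsoid. To go beyond this bound, we propose a convex program that attaches a weight and a vector to each inequality. We obtain a feasible point from the stationarity equations of a profiled Gaussian variational lower bound. We then prove a small-ball version of the sub-Gaussian comparison theorem, which turns every feasible point into an upper bound on the volume. We also give a deterministic approximate separation routine for the program. The resulting algorithm runs in polynomial time and approximates the $n$th root of the volume within $\exp(O(\sqrt{\log\log m}))=(\log m)^{o(1)}$. The same guarantee holds for polytopes given by $m$ vertices.

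*Keywords:* Derandomization, Gaussian small-ball probability, Polytope volume, Sub-Gaussian comparison, Variational lower bound.

## 1 Introduction

Volumes of high-dimensional polytopes arise as probabilities, as normalizing constants and as limits of counting problems. Exact computation is #P-hard (Dyer and Frieze, 1988), while random walks give a fully polynomial approximation scheme (Dyer et al., 1991). The accuracy attainable without randomness is a long-standing question. We measure it on the scale of $v(K)=\mathrm{vol}(K)^{1/n}$.

For bodies given by a membership oracle, the answer is essentially known. Elekes (1986) and Bárány and Füredi (1987) showed that polynomially many deterministic queries leave an uncertainty in $v(K)$, of order at least $\sqrt{n/\log n}$ in the latter work. Dadush and Vempala (2013) reached a constant factor in time $2^{O(n)}$. These lower bounds do not apply when the inequalities are listed.

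For explicit polytopes, the largest inscribed ellipsoid determines $v(K)$ within $O(\sqrt{\log(1+m/n)})$ (Carl and Pajor, 1988; Gluskin, 1989; Ball and Pajor, 1990; Ball, 1991). Barvinok and Rudelson (2021) approximate the volume within a factor exponential in $m-n$, and special families admit better estimates (Gamarnik and Smedira, 2023; Narayanan and Srivastava, 2025). The closest work is Tandon (2026), whose algorithm has ratio $O(1+\sqrt{\log(1+m/n)/k})$ and takes time polynomial in the input length and $\binom{n+3k}{n}$. For $m=n^2$, it gives a constant factor in time $n^{O(\log n)}$, but its polynomial-time guarantee remains $O(\sqrt{\log n})$.

We show that no fixed power of the logarithm is necessary. Our deterministic polynomial-time algorithm returns $\hat v$ with
$$\hat v\le v(K)\le \exp\big(C\sqrt{\log\log m}\big)\,\hat v .$$
For polynomially many inequalities, the error in the volume thus falls from $O(\log n)^{n/2}$ to $(\log n)^{o(n)}$. We do not reach $C^n$. The main new tool is a Gaussian comparison inequality that remains informative for sets of very small Gaussian measure.

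Section 2 introduces the program and the variational construction, and Section 3 states their properties. Section 4 gives the algorithm and the main theorem. Section 5 contains two applications, and Section 6 lists open questions. The proofs are in Appendices A–D.

## 2 Program and estimation

### 2.1 Proposed program

Let $K\subset\mathbb R^n$ be a bounded, full-dimensional polytope given by $m$ rational inequalities, so that $n<m$. We write $|\cdot|$ for the Euclidean norm and $B$ for its unit ball. The vector $G$ is standard Gaussian with law $\gamma$. The letters $c,C$ denote positive absolute constants, and $\operatorname{sym}A=(A+A^{\mathsf T})/2$.

We make two reductions. First, a Cartesian power of $K$ has the same value of $v$. Taking the power $\max(m,m_0)$ for a large absolute constant $m_0$, we may assume $m_0\le m\le n^2$. Second, an inscribed ellipsoid with at least half the maximal volume can be computed in polynomial time (Khachiyan and Todd, 1993). After a rational affine map, we may therefore assume
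$$K=\{x:a_i\cdot x\le1,\ i\le m\},\qquad |a_i|\le 1, \tag{1}$$
and that every ellipsoid in $K$ has volume at most $2\,\mathrm{vol}(B)$.

Put $L=\lceil100\log m\rceil$. The variables of the program are $\lambda_i\in\mathbb R$ and $w_i\in\mathbb R^n$ for $i\le m$. Write $z_i=w_i/\lambda_i$ and $M=I+\operatorname{sym}\sum_i a_iw_i^{\mathsf T}$. At level $\rho>0$, the constraints are as follows.

- **(P1)** $\lambda_i\ge1/m$ and $|z_i|^2\le L$ for all $i$; $\ \sum_i\lambda_i\le2n$; and $|\sum_i\lambda_ia_i|\le3$.
- **(P2)** $M\succ0$ and $\det M\ge\rho^n$.
- **(P3)** $\sum_i\lambda_iz_iz_i^{\mathsf T}\preceq L^4I$.
- **(P4)** $\sum_i\lambda_i(x\cdot z_i-2t)_+\le L^42^{-t^2}$ for all $|x|\le1$ and all integers $t\ge1$.

They define a convex set of points $(\lambda,w)$. The algorithm will certify the following condition in place of (P4).

- **(P4′)** $\sum_{i:\,x\cdot z_i\ge12t}\lambda_i\le L^62^{-t^2}$ for all unit $x$ and all positive integers $t$ with $t^2\ge\log_2L$.

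We call $(\lambda,w)$ a *certificate at level $\rho$* if it satisfies (P1)–(P3) and (P4′). A certificate may have total weight of order $n$, but only polylogarithmic weight can point far in any one direction. This resembles the notion of a spread measure (Frankston et al., 2021).

### 2.2 Estimation

To relate the program to the volume, we soften the constraints and profile out a projection. Given at most $2m$ vectors $b_j$ with $|b_j|\le L$, define
$$V(g)=\min_x\Big\{\tfrac12|g-x|^2+\sum_je^{b_j\cdot x-2L}\Big\}. \tag{2}$$
Let $X(g)$ be the minimizer, and put $y_j(g)=e^{b_j\cdot X(g)-2L}$ and $|y|_1=\sum_jy_j$. The Moreau envelope $V$ is convex and differentiable, with
$$F(g):=\nabla V(g)=g-X(g)=\sum_jy_j(g)b_j .$$

**Lemma 1.** *The maps $F$ and $\sqrt y=(\sqrt{y_j})_j$ are 1-Lipschitz for the Euclidean norms. Moreover,*
$$F\cdot X\ge L|y|_1-1,\qquad b_j\cdot X\le3L+e^{-L}|y|_1 .$$

Now take $b_i=a_i$. For $x\in\mathbb R^n$ and symmetric $T\succ0$, let
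$$\mathcal L(x,T)=\log\det T-\mathrm EV(x+LTG)-\operatorname{tr}T. \tag{3}$$
Up to an additive constant, the first two terms form the Gaussian variational lower bound for $\log\int e^{-V}$ (see Opper and Archambeau, 2009). The last term keeps $T$ bounded. At a maximizer, put $g=x+LTG$ and
$$\lambda_i^\circ=L\,\mathrm Ey_i(g),\qquad w_i^\circ=L\,\mathrm E[y_i(g)G]. \tag{4}$$
These expectations occur only in the analysis. The algorithm never evaluates them.

## 3 Asymptotic analysis

We show that the largest level admitting a certificate is close to $1/v(K)$. Define
$$r=\lceil\sqrt{\log L}\,\rceil,\qquad u=10^r,\qquad\delta=e^{-u},\qquad\phi(t)=e^{t^2}-1 .$$
As $m\to\infty$, we have $u=o(L)$, and every fixed power of $L$ is $\exp(o(2^r))$. Also $L\le e^{r^2}\le L^2$. Since $m\ge m_0$, we use these relations freely.

**Theorem 1.** *The function (3) attains its maximum. If $\rho\le1/(300\,v(K))$, then every point within distance $1/(2m)$ of $(\lambda_i^\circ+2/m,\ w_i^\circ)_{i\le m}$ satisfies (P1)–(P4).*

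The converse rests on a comparison inequality, for which we impose three conditions.

- **(C1)** $Q=\{x:|q_i\cdot x|\le1,\ i\le m\}$ is bounded, and $|q_i|\le1$. Its norm is $\|x\|_Q=\max_i|q_i\cdot x|$.
- **(C2)** The random vector $z$ takes finitely many values, $|z|^2\le L$, and $\mathrm E\phi(x\cdot z)\le1/P$ for every unit $x$.
- **(C3)** $\delta^{-2}\le P\le m$, and $\mathrm E\operatorname{dist}(G,Q/4)^2\le\delta^2P/2$.

**Theorem 2.** *Under (C1)–(C3), $\ \mathrm E\|z\|_Q\le e^{Cr}$.*

The comparison theorem of Talagrand (1987) bounds $\mathrm E\|z\|_Q$ for sub-Gaussian $z$ when $\gamma(Q)\ge1/2$. Theorem 2 asks for tails that are smaller by the factor $P$. In exchange, by fact (F2) below, $\gamma(Q/4)\ge e^{-\delta^2P/4}$ is enough. A metric characterization of such small-ball probabilities is given by Mourtada (2026). The advantage of (C2) for our purpose is that it can be tested approximately in polynomial time.

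**Theorem 3.** *If there is a certificate at level $\rho$, then $v(K)\le e^{Cr}/\rho$.*

Together, Theorems 1 and 3 describe $v(K)$, within $e^{Cr}$, by a program in $m(n+1)$ variables that contains no integrals.

## 4 Implementation

### 4.1 Algorithm

Constraint (P4) involves infinitely many directions. Given a rational point $(\lambda,w)$, we first test (P1)–(P3) exactly. We then perform the following steps for each positive integer $t$ with $\log_2L\le t^2\le L$ and each $i_0\le m$. Put $R=64L\,2^{t^2}$ and $h=\lceil L/t^2\rceil$.

1. Form $\mathcal N=\{i:z_i\cdot z_{i_0}\ge1\}$, and skip $i_0$ if this set is empty. Make a list in which each $i\in\mathcal N$ occurs $n_i=\lceil Rm\lambda_i\rceil$ times. Add blanks to reach a prime length $p$, at most doubling the length.
2. For each $(\alpha,\alpha')\in\mathbb F_p^2$, read the entries in positions $\alpha+j\alpha'$, $j=1,\dots,R$.
3. For each $h$-tuple of nonblank entries just read, with repetition allowed, average the corresponding $z_i$. If the average is nonzero, rescale it by a power of two to length in $(1/2,1]$, and test (P4) at this vector and this $t$.

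The point is accepted if no test fails.

**Proposition 1.** *This routine runs in deterministic polynomial time. An accepted point is a certificate. Otherwise the routine yields a rational cut through the point that retains every solution of (P1)–(P4), or shows that there is no solution.*

### 4.2 Level selection

For each power of two $\rho\in[m^{-2},m]$, we run the central-cut ellipsoid method with this routine. We stop when a point is accepted, or when the solution set is shown to contain no ball of radius $1/(2m)$. Let $\hat\rho$ be the largest level at which a point is accepted. We return $\hat v=1/(600\hat\rho)$, rescaled to undo the normalization (1).

**Theorem 4.** *Given a bounded, full-dimensional polytope $K\subset\mathbb R^n$ by $m\ge3$ rational inequalities, the algorithm computes a rational $\hat v$ with*
$$\hat v\le\mathrm{vol}(K)^{1/n}\le\exp\big(C\sqrt{\log\log m}\big)\,\hat v .$$
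*It is deterministic, and its running time is polynomial in the input length.*

## 5 Applications

Theorem 4 extends to a full-dimensional polytope $K=\operatorname{conv}(x_1,\dots,x_m)$. Let $D=\operatorname{conv}\{\pm(x_i-x_1)\}$. Then $K-x_1\subset D\subset K-K$, so $v(K)\le v(D)\le4v(K)$ by Rogers and Shephard (1957). Santaló's inequality and Bourgain and Milman (1987) give $c/n\le v(D)v(D^\circ)\le C/n$. It suffices to apply Theorem 4 to the polar $D^\circ$, which is defined by at most $2m$ explicit inequalities.

The theorem also applies to normalizing constants. Let $f$ be a maximum of $m$ rational affine functions, with bounded sublevel sets and $\min f=0$. Convexity gives $\mathrm{vol}\{f\le t\}\le\max\{1,(t/n)^n\}\,\mathrm{vol}\{f\le n\}$. Hence
$$e^{-n}\mathrm{vol}\{f\le n\}\le\int e^{-f}\le2\,\mathrm{vol}\{f\le n\},$$
and the integral is approximated within $(\log m)^{o(n)}$.

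## 6 Discussion

We have approximated the $n$th root of the volume of an arbitrary explicit polytope, in deterministic polynomial time, within a factor that grows more slowly than every power of $\log m$.

Three questions remain. First, we do not know whether a constant factor is possible in polynomial time. Our loss comes mainly from the two recursions of depth $r$ in Appendix B. Second, our bound depends on $m$ rather than $m/n$. It improves the earlier guarantees for $n^{1+\varepsilon}\le m\le\exp((\log n)^{O(1)})$, but they remain better when $m$ is nearly linear or extremely large. Finally, the degree of the polynomial running time is large, so the algorithm is of theoretical interest only.

## Appendix A. Standard facts and proofs of Lemma 1 and Theorem 1

Write $\mathrm{KL}(\nu)$ for the relative entropy of $\nu$ with respect to $\gamma$, and $I(\cdot\,;\cdot)$ for mutual information. We use four standard facts.

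- **(F1)** For Lipschitz $f$, $\int f\,d\nu-\mathrm{KL}(\nu)\le\log\mathrm Ee^{f(G)}$, with equality when $d\nu\propto e^fd\gamma$.
- **(F2)** There is a coupling of $Y\sim\nu$ and $G$ with $\mathrm E|Y-G|^2\le2\,\mathrm{KL}(\nu)$ (Talagrand, 1996).
- **(F3)** Under $\gamma$, $\operatorname{Var}f\le\mathrm E|\nabla f|^2$ and $\log\mathrm Ee^{f-\mathrm Ef}\le\operatorname{Lip}(f)^2/2$. In particular, if $\sqrt H$ is $s$-Lipschitz, then $\mathrm EH^2\le(\mathrm EH)^2+4s^2\,\mathrm EH$.
- **(F4)** For bounded $z$ independent of $G$, $\ I(z;\sqrt\tau z+G)=\frac12\int_0^\tau\mathrm E\big|z-\mathrm E[z\mid\sqrt sz+G]\big|^2ds$ (Guo et al., 2005).

**Proof of Lemma 1.** Let $\Delta$ denote the difference between values at two points. Since $\Delta g=\Delta F+\Delta X$,
$$\Delta F\cdot\Delta g=|\Delta F|^2+\sum_j\Delta y_j\,\Delta\log y_j\ge|\Delta F|^2+4|\Delta\sqrt y|^2 .$$
The left side is at most $|\Delta F||\Delta g|$, which gives both Lipschitz bounds. Next, $b_j\cdot X=2L+\log y_j$. The other two claims follow from $y(L+\log y)\ge-e^{-L}$, from $2me^{-L}\le1$, and from $\log y\le L+e^{-L}y$. ∎

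**Proof of Theorem 1.**

*Step 1: stationarity.* Since $K$ is bounded, $V(x)\to\infty$ as $|x|\to\infty$. Also $\mathrm EV(x+LTG)\ge V(x)\ge0$. Hence (3) has compact superlevel sets and attains its maximum. At a maximizer, with $F=F(g)$,
$$\mathrm EF=0,\qquad T^{-1}=I+L\operatorname{sym}\mathrm E[FG^{\mathsf T}]. \tag{5}$$
Thus $\sum_i\lambda_i^\circ a_i=0$, and the matrix $M$ associated with $w^\circ$ is $T^{-1}$.

Let $\xi$ be a unit eigenvector of $T$ with eigenvalue $t$. Gaussian integration by parts in (5) gives $1/t-1=L^2t\,\xi^{\mathsf T}\mathrm E[\nabla^2V(g)]\xi\ge0$. So $T\preceq I$.

Equation (5) also gives $\mathrm E[F\cdot g]=n-\operatorname{tr}T$. Since $F\cdot g=|F|^2+F\cdot X$, Lemma 1 yields
$$\mathrm E\big[|F|^2+L|y|_1\big]\le n+1. \tag{6}$$

*Step 2: the determinant.* With probability at least $1/2$, we have $|F|^2+L|y|_1\le4n$. On this event, Lemma 1 gives $X\in4LK$, so
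$$g/L\in D:=4K+(2\sqrt n/L)B .$$
The density of $g/L$ is at most $1/\det T$. Therefore $\det T\le2\,\mathrm{vol}(D)$.

The symmetric set $K_0=L(K\cap-K)$ has $\gamma(K_0)\ge1/2$ by a union bound. By symmetry and Jensen's inequality, $\gamma(K_0+\xi)\ge e^{-|\xi|^2/2}/2$ for every $\xi$. Hence $\Pr(x'+G/L\in5K)\ge e^{-2n}/2$ for each $x'\in D$. Integration over $x'$ gives $\mathrm{vol}(D)\le2e^{2n}5^n\mathrm{vol}(K)$. Consequently $(\det T)^{1/n}\le150\,v(K)$.

*Step 3: covariance and tails.* The map $G\mapsto\sqrt{Ly(g)}$ is $L^{3/2}$-Lipschitz. For a unit vector $\xi$, let $\partial_\xi$ denote the derivative in $G$. Integration by parts and Cauchy–Schwarz give
$$\sum_i\frac{(\xi\cdot w_i^\circ)^2}{\lambda_i^\circ}\le4\sum_i\mathrm E\big(\partial_\xi\sqrt{Ly_i}\big)^2\le4L^3 .$$

Fix a set $S$ of indices, a real $t\ge1$ and $|\xi|\le1$. With $H=L\sum_{i\in S}y_i$,
$$\sum_{i\in S}(\xi\cdot w_i^\circ-2t\lambda_i^\circ)=\mathrm E[H(\xi\cdot G-2t)]\le2L^3e^{-t^2}. \tag{7}$$
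To see this, note that $\mathrm E[H\,\xi\cdot G]=\mathrm E\partial_\xi H\le2(L^3\mathrm EH)^{1/2}$. So the expectation in (7) is nonpositive if $\mathrm EH\ge L^3$. Otherwise $\mathrm EH^2\le5L^6$ by (F3), and we use Cauchy–Schwarz with $\mathrm E(\xi\cdot G-2t)_+^2\le e^{-2t^2}/2$.

Taking $S=\{i\}$ and $t=\sqrt L/4$ in (7) gives $|w_i^\circ|\le\frac12\sqrt L\,\lambda_i^\circ+1/m$.

*Step 4: perturbation.* A point of the stated ball has the form $(\lambda_i^\circ+\lambda_i',\,w_i^\circ+w_i')$, with $1/m\le\lambda_i'\le3/m$ and $|w_i'|\le1/(2m)$. Constraint (P1) follows from (5), (6) and the last bound. The functions $(\xi\cdot w)^2/\lambda$ and $(\xi\cdot w-2t\lambda)_+$ are subadditive in $(\lambda,w)$. So the perturbation adds at most $3$ in (P3) and nothing in (P4). Finally, $M\succeq T^{-1}-I/2\succeq T^{-1}/2$, and Step 2 gives (P2). ∎

## Appendix B. Proof of Theorem 2

We first show that, when the multipliers $y_j$ have small total mean, the map $F$ barely fluctuates in the direction of $z$. Put $\beta=(23ue^r)^{-1/2}$ and $\epsilon_d=\exp(-5^{-d-1}u)$.

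**Lemma 2.** *Let $P\ge1$. Let $F=\sum_jy_jb_j$ be a finite sum with $y_j>0$ and $|b_j|\le L$. Suppose that $F$ and $\sqrt y$ are 1-Lipschitz, and that $\sigma_j=\mathrm Ey_j(G)$ satisfies $\sum_j\sigma_j\le\delta P$. Put*
$$\bar F=F-\mathrm EF(G),\qquad\Lambda(x)=\log\mathrm Ee^{x\cdot\bar F(G)} .$$
*Let $d\in\{0,\dots,r\}$. If a random vector $z$ satisfies*
$$|z|^2\le e^{rd},\qquad\mathrm E\phi(x\cdot z/\beta)\le1/P\ \text{ for all unit }x, \tag{8}$$
*then $\mathrm E\Lambda(2^{-d}z)\le\epsilon_d$.*

The proof reveals $z$ gradually through a Gaussian channel. This way of reducing correlations comes from stochastic localization (Eldan, 2020; El Alaoui and Montanari, 2022).

**Proof.** Let $\Sigma=\sum_j\sigma_jb_jb_j^{\mathsf T}$. We have $\operatorname{tr}\Sigma\le L^2\delta P$ and $\mathrm Ezz^{\mathsf T}\preceq I/P$. We use induction on $d$.

For $d=0$, fix $z$ and let $f=z\cdot\bar F$, which is 1-Lipschitz. The Lipschitz bound on $\sqrt y$ gives $|\nabla f|^2\le4\sum_jy_j(b_j\cdot z)^2$. By (F3),
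$$\Lambda(z)\le\mathrm E\big[|f|e^{|f|}\big]\le(4z^{\mathsf T}\Sigma z)^{1/2}(2e^2)^{1/2} .$$
Averaging over $z$ gives $\mathrm E\Lambda(z)\le8L\sqrt\delta\le\epsilon_0$.

Now let $d\ge1$. Put $k=e^{rd}\le L^2$, $\theta=2^{-d}$ and $\epsilon=\epsilon_{d-1}$. Note that $\delta^{1/5}\le\epsilon\le\exp(-2^r)$.

*Step 1: the tilted measure.* Let $d\nu_z=e^{\theta z\cdot\bar F-\Lambda(\theta z)}d\gamma$ and $\mu(z)=\int\bar F\,d\nu_z$. Then
$$\Lambda(\theta z)+\mathrm{KL}(\nu_z)=\theta z\cdot\mu(z), \tag{9}$$
and both terms on the left are nonnegative. By (F2), $|\mu(z)|^2\le2\,\mathrm{KL}(\nu_z)$. It follows that $\mathrm{KL}(\nu_z)\le2k$ and $|\mu(z)|\le2\sqrt k$. By (F3), the density of $\nu_z$ has $L^2(\gamma)$ norm at most $e^k$.

Let $\sigma_j(z)=\int y_j\,d\nu_z$. The coupling in (F2) and the triangle inequality in $L^2$ give
$$\sum_j\Big(\sqrt{\sigma_j(z)}-\sqrt{\sigma_j}\Big)^2\le4k. \tag{10}$$

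*Step 2: a random index.* Divide the indices into sets $S_1,S_2,S_3$, depending on $z$, according to whether $\sigma_j(z)/\sigma_j$ lies in $(0,4]$, in $(4,e^{2k+2u}]$, or above $e^{2k+2u}$. By (10), $\sum_{S_2\cup S_3}\sigma_j(z)\le16k$.

For $H=\sum_{S_3}y_j$, this gives $\mathrm EH(G)\le16ke^{-2k-2u}\le1$. By Cauchy–Schwarz and (F3),
$$\sum_{S_3}\sigma_j(z)\le e^k\big(5\,\mathrm EH(G)\big)^{1/2}\le9\sqrt k\,\delta .$$

Let $\Pi$ project onto the eigenspaces of $\Sigma$ with eigenvalues at most $\sqrt\delta$. Its kernel has dimension at most $L^2\sqrt\delta P$, so
$$\mathrm E|z-\Pi z|^2\le L^2\sqrt\delta. \tag{11}$$
On $S_1$ we have $|\sigma_j(z)-\sigma_j|\le3\sqrt{\sigma_j}\,|\sqrt{\sigma_j(z)}-\sqrt{\sigma_j}|$. Hence (10) and Cauchy–Schwarz give
$$\Big|\Pi\sum_{S_1}(\sigma_j(z)-\sigma_j)b_j\Big|\le6\sqrt k\,\delta^{1/4} .$$

Given $z$, draw an index $A$ equal to $j\in S_2$ with probability $(\sigma_j(z)-\sigma_j)/(16k)$. With the remaining probability put $A=0$, and set $b_0=0$. Since $\mu(z)=\sum_j(\sigma_j(z)-\sigma_j)b_j$,
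$$\big|\Pi\mu(z)-16k\,\mathrm E[\Pi b_A\mid z]\big|\le7\sqrt k\,\delta^{1/4}. \tag{12}$$

Given $z$, also draw $Y\sim\nu_z$ and $G'\sim\gamma$, independently of each other and of $A$. For $0\le\tau\le16u$, define
$$O_\tau=\sqrt\tau z+G',\qquad\ell_\tau=(A,O_\tau),\qquad\kappa(\tau)=\mathrm E\,\mathrm{KL}\big(\operatorname{Law}(Y\mid\ell_\tau)\big).$$
By convexity, $\kappa(\tau)\le2k$. By conditional independence and (F2),
$$\mathrm E[\Pi b_A\cdot\mu(z)]=\mathrm E[\Pi b_A\cdot\bar F(Y)]\le L\sqrt{2\kappa(0)} .$$
Taking the inner product with $\mu(z)$ in (12), we obtain
$$\mathrm E|\Pi\mu(z)|^2\le16kL\sqrt{2\kappa(0)}+14k\delta^{1/4}. \tag{13}$$
It remains to bound $\kappa(0)$.

*Step 3: the posterior mean is shorter than $z$.* Fix $\tau$, and write $\ell=\ell_\tau$ and $\hat z=\mathrm E[z\mid\ell]$. Consider the law on indices with mass $1/2$ at $0$ and mass $\sigma_j/(2\sum_i\sigma_i)$ at $j$. Its product with $\gamma$ is a reference law for $\ell$. Let $p(\ell\mid z)$ and $p(\ell)$ be the conditional and marginal densities with respect to it. By the definition of $S_2$,
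$$p(\ell\mid z)\le Pe^{2k+2u}\exp\big(\sqrt\tau z\cdot O_\tau-\tau|z|^2/2\big).$$
The last factor has expectation at most $e^{\tau k}$, and $\mathrm E[1/p(\ell)]\le1$. Two applications of Markov's inequality show that
$$\mathcal E=\{p(\ell\mid z)/p(\ell)\le Pe^{22uk}\}$$
has probability at least $1-2\delta$.

Put $\tilde z=\mathrm E[z\mathbf 1_{\mathcal E}\mid\ell]$. The ratio defining $\mathcal E$ is the density of the posterior law of $z$ with respect to its prior law. So for every unit $x$, Jensen's inequality and (8) give
$$\phi(x\cdot\tilde z/\beta)\le\mathrm E[\phi(x\cdot z/\beta)\mathbf 1_{\mathcal E}\mid\ell]\le e^{22uk} .$$
Thus $|\tilde z|^2\le23uk\beta^2=e^{r(d-1)}$. Taking expectations in the first inequality shows that $\tilde z$ also satisfies the second part of (8). The induction hypothesis and (F1), applied conditionally on $\ell$, give
$$2\theta\,\mathrm E[\tilde z\cdot\bar F(Y)]\le\kappa(\tau)+\epsilon .$$
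Moreover, $\mathrm E|\hat z-\tilde z|\le2\delta\sqrt k$ and $|\mathrm E[\bar F(Y)\mid\ell]|\le2\sqrt k$. As $4k\delta\le\epsilon/2$, we conclude that
$$\theta\,\mathrm E[\hat z\cdot\bar F(Y)]\le\kappa(\tau)/2+\epsilon. \tag{14}$$

*Step 4: transport to a Gaussian.* Conditionally on $\ell$, use (F2) to couple $Y$ with $Y'\sim\gamma$. Generate $Y'$ from $(Y,\ell)$ and fresh randomness only. Then $Y'$ is independent of $\ell$, and $\mathrm E|Y-Y'|^2\le2\kappa(\tau)$. Data processing and the chain rule give
$$\mathrm E\,\mathrm{KL}\big(\operatorname{Law}(Y'\mid z,\ell)\big)=I(z;Y'\mid\ell)\le I(z;Y\mid\ell)=\mathrm E\,\mathrm{KL}(\nu_z)-\kappa(\tau).$$
Apply (F1) to the law of $Y'$ given $(z,\ell)$, with $f=\theta z\cdot\bar F$, and compare with (9). This yields
$$\kappa(\tau)\le\theta\,\mathrm E\big[z\cdot(\bar F(Y)-\bar F(Y'))\big].$$
Here $z$ may be replaced by $\mathrm E[z\mid\ell,Y]$, and $\mathrm E[\hat z\cdot\bar F(Y')]=0$. Put $D(\tau)=\mathrm E\big|\mathrm E[z\mid\ell,Y]-\hat z\big|^2$. By (14) and the Lipschitz bound on $F$,
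$$\kappa\le\kappa/2+\epsilon+\sqrt{2D\kappa}\le3\kappa/4+\epsilon+2D. \tag{15}$$

*Step 5: conclusion.* Since $O_\tau$ and $Y$ are independent given $(z,A)$, fact (F4) gives
$$\kappa(\tau)-\kappa(0)=I(Y;O_\tau\mid A)=I(z;O_\tau\mid A)-I(z;O_\tau\mid A,Y)=\tfrac12\int_0^\tau D(s)\,ds .$$
By (15), $\kappa'\ge(\kappa-4\epsilon)/16$ almost everywhere. So $(\kappa(\tau)-4\epsilon)e^{-\tau/16}$ is nondecreasing. Evaluating at $\tau=16u$ gives $\kappa(0)\le4\epsilon+2k\delta\le5\epsilon$. Finally, (9), (11) and (13) give
$$\mathrm E\Lambda(\theta z)\le\sqrt k\,\big(\mathrm E|\Pi\mu(z)|^2\big)^{1/2}+2\sqrt k\,L\delta^{1/4}\le L^3\epsilon^{1/4}\le\epsilon^{1/5}=\epsilon_d .\qquad∎$$

**Proof of Theorem 2.** After multiplying by an independent sign, we may assume that $z$ is symmetric. Let $N=\lfloor\delta^2P\rfloor\ge1$, so that $\mathrm E\operatorname{dist}(G,Q/4)^2\le N$. Let $\|\cdot\|_*$ be the dual norm of $\|\cdot\|_Q$. We use (2) with the $2m$ vectors $\pm Lq_i$. Then $\|F\|_*\le L|y|_1$.

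*Step 1: denoising.* This step is a form of the basic inequality for the lasso. Let $1\le\theta\le L^2$ and $\|g_0\|_*\le2\theta N$. Evaluate $X,F,y$ at $g_0+G$, and put $W=F-g_0=G-X$. Then
$$|W|^2=W\cdot G-F\cdot X+g_0\cdot X .$$
Splitting $G$ at its nearest point in $Q/4$ gives
$$W\cdot G\le\tfrac14\big(L|y|_1+2\theta N\big)+\tfrac12|W|^2+\tfrac12\operatorname{dist}(G,Q/4)^2 .$$
Lemma 1 gives $F\cdot X\ge L|y|_1-1$. Since $2\theta N\le e^L$, it also gives $g_0\cdot X\le6\theta N+\frac14L|y|_1$. Combining these bounds,
$$\mathrm E\big[\,|F(g_0+G)-g_0|^2+L|y(g_0+G)|_1\big]\le16\theta N. \tag{16}$$
In particular, $\mathrm E|y(g_0+G)|_1\le16L\delta^2P\le\delta P$. So Lemma 2 applies to $F(g_0+\cdot)$.

*Step 2: recursion.* Let $z^1,\dots,z^N$ be independent copies of $z$, and put $Z=\sum_iz^i$. Define
$$\Gamma(s)=\sup_R\ \mathrm E[Z\cdot R]/N ,$$
where $R$ ranges over functions of $(z^1,\dots,z^N)$ with $\|R\|_*\le N$ everywhere and $\mathrm E|R|^2\le Ns$. Cauchy–Schwarz gives $\Gamma(s)\le1$ for $s\le1/L$.

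Choose an odd function $q(z)\in\{0,\pm q_1,\dots,\pm q_m\}$ with $q(z)\cdot z=\|z\|_Q$. The choice $R=\sum_iq(z^i)$ shows that $\mathrm E\|z\|_Q\le\Gamma(1)$. We claim that
$$\Gamma(s)\le2^re^r/\beta+18\,\Gamma(se^{-r})\qquad(1/L<s\le1). \tag{17}$$
Since $e^{-r^2}\le1/L$, at most $r$ applications of (17) give $\Gamma(1)\le e^{Cr}$.

To prove (17), take $R$ as in the definition of $\Gamma(s)$, and put $\theta=e^r/s\le L^2$. Write $R=\sum_{d\ge0}R_d$ for its Hoeffding decomposition by degree, and let
$$S=2\theta\sum_d2^{-d}R_d .$$
The sum is the average of $R$ when each argument is resampled with probability $1/2$. Hence $\|S\|_*\le2\theta N$. Let $\mathrm E_i$ denote averaging over $z^i$. Since $Z$ has degree one and $4d\le4^d$,
$$\mathrm E[Z\cdot S]=\theta\,\mathrm E[Z\cdot R],\qquad\sum_i\mathrm E|S-\mathrm E_iS|^2=4\theta^2\sum_dd\,4^{-d}\,\mathrm E|R_d|^2\le\theta e^rN. \tag{18}$$

Let $U=\int F(S+g)\,d\gamma(g)$. By (16), $R'=(S-U)/(18\theta)$ satisfies $\|R'\|_*\le N$ and $|R'|^2\le N/\theta=Nse^{-r}$. Thus
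$$\mathrm E[Z\cdot(S-U)]\le18\,\theta N\,\Gamma(se^{-r}). \tag{19}$$

Now fix $i$ and condition on the other copies of $z$. Let $\Lambda$ be the function of Lemma 2 for the map $F(g_0+\cdot)$, where $g_0=\mathrm E_iS$. The vector $\beta z^i$ satisfies (8) with $d=r$, so $\mathrm E_i\Lambda(2^{-r}\beta z^i)\le1$. Apply (F1) to the Gaussian law with mean $S-g_0$ and identity covariance. Since $\mathrm Ez^i=0$, we get
$$2^{-r}\beta\,\mathrm E_i[z^i\cdot U]\le\tfrac12\mathrm E_i|S-\mathrm E_iS|^2+1 .$$
Summing over $i$ and using (18) gives $\mathrm E[Z\cdot U]\le\theta N2^re^r/\beta$. Together with (19) and the first identity in (18), this proves (17). ∎

## Appendix C. Proof of Theorem 3

We first find a center and coordinates in which (C3) holds. They are needed only for the proof. The construction uses the $K$-convexity multiplier argument (Pisier, 1989). A symmetric core, Caffarelli's map and Gaussian averaging are also combined in Tandon (2026).

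**Lemma 3.** *We have $K\subset12nB$. There are $x^*\in K/2$ and a symmetric matrix $0\prec T\preceq I/2$ with $(\det T)^{1/n}\ge c\,v(K)/u$ such that, for $s_i=1-a_i\cdot x^*$ and $Q=\{x:|Ta_i\cdot x|\le s_i,\ i\le m\}$,*
$$\mathrm E\operatorname{dist}(G,Q/4)^2\le\delta^3n .$$

**Proof.**

*Step 1: a volume bound.* Let $x_0+AB$, with $A\succ0$, be the largest ellipsoid in $K$. Then $\det A\le2$. By convexity, $K$ contains a translate of $\frac12(I+A)B$, so $\det\frac12(I+A)\le\det A$. The eigenvalues $\alpha$ of $A$ therefore satisfy $\prod\frac{1+\alpha}{2\sqrt\alpha}\le\sqrt2$. Each factor is at least one, so all eigenvalues lie in $[1/6,6]$.

John's theorem gives $K\subset x_0+nAB$. As $0\in K$, it follows that $K\subset12nB$. The theorem also gives unit vectors $\omega_j$ and weights $c_j>0$ with
$$\sum_jc_j\omega_j=0,\qquad\sum_jc_j\omega_j\omega_j^{\mathsf T}=I,\qquad\omega_j\cdot A^{-1}(x-x_0)\le1\ \text{ on }K .$$
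Let $f(x)=\sum_jc_j|\omega_j\cdot A^{-1}x|$. Then $f\le2n$ on $K-x_0$, and $f(x)\le6\sqrt n|x|$. Thus $f\le14n$ on $D=\frac12(K-K)+2\sqrt nB$. The geometric Brascamp–Lieb inequality (Ball, 1991) states that $\int\prod_jf_j(\omega_j\cdot x)^{c_j}dx\le\prod_j(\int f_j)^{c_j}$ for $f_j\ge0$. It gives $\int e^{-f}\le2^n\det A$, and hence $\mathrm{vol}(D)\le C^n$.

*Step 2: a symmetric core.* The identity $\int_K\mathrm{vol}(K\cap(2x-K))\,dx=2^{-n}\mathrm{vol}(K)^2$ gives $x_1\in K$ such that $K_1=(K-x_1)\cap(x_1-K)$ has volume at least $2^{-n}\mathrm{vol}(K)$. We have $K_1\subset\frac12(K-K)$ and $\Pr(|G|\le2\sqrt n)\ge3/4$. By Anderson's inequality, $\gamma(K_1-x)\le\gamma(K_1)$ for all $x$. Therefore
$$\gamma(K_1)\,\mathrm{vol}(D)\ge\int_D\gamma(K_1-x)\,dx\ge\tfrac34\mathrm{vol}(K_1),$$
and $\gamma(K_1)\ge c^n\mathrm{vol}(K)$.

*Step 3: a nearly linear map into the core.* By Caffarelli's theorem (Caffarelli, 2000; Fathi et al., 2020), there is a 1-Lipschitz gradient of a convex function, $\Phi$, that carries $\gamma$ to $\gamma(\cdot\mid K_1)$. It has mean zero, so $\mathrm E|\Phi(G)|^2\le n$. Put $T_1=\mathrm E\nabla\Phi(G)\preceq I$. The change of variables formula gives, almost everywhere,
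$$\log\det\nabla\Phi(g)=\log\gamma(K_1)+\tfrac12|\Phi(g)|^2-\tfrac12|g|^2 .$$
By concavity of $\log\det$, we obtain $\det T_1\ge e^{-n/2}\gamma(K_1)$.

Let $J=4u$. Bernstein's inequality gives $|p'(0)|\le2J\max_{[-1/2,1/2]}|p|$ for polynomials of degree at most $J$. By Hahn–Banach, there is a signed measure $\chi$ on $[-\frac12,\frac12]$, of total variation at most $2J$, with $\int p\,d\chi=p'(0)$ for these polynomials. Define
$$\Psi(g)=\int\mathrm E\,\Phi\big(sg+\sqrt{1-s^2}\,G\big)\,d\chi(s).$$
This map takes values in $2JK_1$. Its Hermite component of degree $d$ is that of $\Phi$ multiplied by $\int s^dd\chi$. The linear component of $\Phi$ is $T_1g$, so
$$\mathrm E|\Psi(G)-T_1G|^2\le(2J)^24^{-J}n .$$

*Step 4: conclusion.* Put $T=T_1/(16J)+I/L$ and $x^*=x_1/2$. The stated bounds on $T$ follow. On $K_1$ we have $|a_i\cdot x|\le2s_i-1$. Hence
$$G^*=T^{-1}\big(\Psi(G)/(16J)+G/L\big)$$
belongs to $Q/4$ whenever $\max_i|a_i\cdot G|\le L/8$. This event fails with probability at most $2me^{-L^2/128}$, and on its complement we bound the distance by $|G|$. Since $\mathrm E|G-G^*|^2\le L^24^{-J}n$, the mean squared distance is at most $L^24^{-J}n+e^{-L}n\le\delta^3n$. ∎

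**Proof of Theorem 3.** Let $t_0=\lceil\sqrt{\log_2L}\,\rceil$ and $b=50t_0$. Fix a unit vector $x$. For the indices with $|x\cdot z_i|<12t_0$, use (P3) and the bound $\phi(s)\le2s^2$ on $[-1,1]$. For those with $12t\le|x\cdot z_i|<12(t+1)$ and $t\ge t_0$, use (P4′). This gives
$$\sum_i\lambda_i\phi(x\cdot z_i/b)\le L^4+2L^6\sum_{t\ge t_0}2^{-t^2}e^{t^2/4}\le3L^6 .$$

Take $x^*,T,s_i,Q$ from Lemma 3. As $s_i\ge1/2$, the vectors $q_i=Ta_i/s_i$ satisfy (C1). By (P1), $\sum_i\lambda_is_i\le2n+3|x^*|\le20n$.

Let $z$ equal $z_i/b$ with probability $\lambda_i\min(s_i,L)/(20n)$, and let it be zero with the remaining probability. Then (C2) holds with $P=n/L^7$. Condition (C3) follows from Lemma 3 and $\sqrt m\le n\le m$. Theorem 2 now gives $\mathrm E\|z\|_Q\le e^{Cr}$.

For every $i$,
$$Ta_i\cdot z_i\le\min\big(s_i\|z_i\|_Q,\,L\big)\le\min(s_i,L)\big(1+\|z_i\|_Q\big).$$
By (P2) and the arithmetic–geometric mean inequality,
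$$n\rho(\det T)^{1/n}\le\operatorname{tr}(TM)=\operatorname{tr}T+\sum_i\lambda_i\,Ta_i\cdot z_i\le n+20n\big(1+be^{Cr}\big).$$
Since $(\det T)^{1/n}\ge c\,v(K)/u$ and $ub=e^{O(r)}$, the theorem follows. ∎

## Appendix D. Proofs of Proposition 1 and Theorem 4

**Proof of Proposition 1.**

*Running time.* Since $\log_2L\le t^2\le L$, we have $R\le2^{3t^2}$ and $h\le2L/t^2$. Thus $R^h\le2^{6L}=m^{O(1)}$. Also $p\le8Rmn$. So there are polynomially many tests, all in rational arithmetic.

*Cuts.* The matrix inequalities in (P2) and (P3) are tested by Gaussian elimination, which supplies a rational violating direction when one exists. Each failed test then identifies a violated convex inequality with a rational subgradient. For the determinant, we use $-\log\det M$. The subgradient gives the cut. If it is zero, the constraints have no solution.

*Accepted points.* Suppose that (P1)–(P3) hold and that (P4′) fails at $(x,t)$. We show that some test fails. Write $\lambda(S)=\sum_{i\in S}\lambda_i$, and let $S=\{i:x\cdot z_i\ge12t\}$. Then $\lambda(S)>L^62^{-t^2}$ and $t^2\le L$.

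The $\lambda$-weighted mean of the $z_i$ over $S$ has squared norm at least $2$. So some $i_0\in S$ has $z_{i_0}$ with inner product at least $2$ with this mean. All inner products $z_i\cdot z_{i_0}$ are at most $L$. Therefore $S'=S\cap\mathcal N$ satisfies
$$\lambda(S')\ge\lambda(S)/L>L^52^{-t^2},$$
whereas $\lambda(\mathcal N)\le L^5$ by (P3). Since $Rm\lambda_i\le n_i\le2Rm\lambda_i$, the entries in $S'$ form a fraction $\pi\ge2^{-t^2}/4$ of the padded list. Thus $R\pi\ge16L$. Let $\bar z$ be the mean of the vectors at these entries. Then $|\bar z|\ge12t$.

We have $R\le p$, so for uniform $(\alpha,\alpha')$ the sampled positions are uniform and pairwise independent. By Chebyshev's inequality, fewer than $R\pi/2$ of them hold entries of $S'$ with probability at most $1/4$. The sum of $z_i-\bar z$ over those entries has mean square at most $R\pi L$. Its norm exceeds $R\pi/2$ with probability at most $1/4$. Hence, for some $(\alpha,\alpha')$, the sampled entries in $S'$ have mean within distance $1$ of $\bar z$.

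An average of $h$ independent draws from these entries has variance at most $L/h\le t^2$; this is Maurey's empirical method. So some enumerated average $\xi$ satisfies $|\xi-\bar z|\le2t$. Then $\bar z\cdot\xi/|\xi|\ge|\xi|-2t\ge8t$, and the rescaled vector $x'$ has $x'\cdot\bar z\ge4t$. Consequently
$$\sum_i\lambda_i(x'\cdot z_i-2t)_+\ge\frac1{2Rm}\sum_{i\in S'}n_i(x'\cdot z_i-2t)\ge\lambda(S')>L^42^{-t^2},$$
and the test of (P4) fails. ∎

**Proof of Theorem 4.** By (P1), all solutions lie in a ball of radius $2n(1+\sqrt L)$. The central-cut ellipsoid method (Grötschel et al., 1988, Theorem 3.2.1) therefore stops in polynomial time. It either reaches an accepted point or encloses all solutions in an ellipsoid of volume smaller than that of a ball of radius $1/(2m)$. Theorem 1 excludes the second outcome when $\rho\le1/(300\,v(K))$.

Since $B\subset K\subset12nB$, we have $2/\sqrt n\le v(K)\le24n$. The grid thus contains a level between $1/(600\,v(K))$ and $1/(300\,v(K))$. It follows that $\hat v\le v(K)$. Proposition 1 and Theorem 3 give $v(K)\le600\,e^{Cr}\hat v$.

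Undoing the affine map multiplies $v$ by the $n$th root of a known rational number, which we round down within a factor of two. The Cartesian power changes $\log\log m$ by at most an additive constant. Hence $r=O(\sqrt{\log\log m})$ in terms of the original $m$. ∎
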